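\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\half}{\tfrac12}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Split weights and regular saturation in type $C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, for all symplectic groups, the conjecture of Kapovich and Millson that tensor product multiplicities are saturated at regular weights. That is, if regular dominant weights of $Sp_{2n}$ add up to an element of the root lattice, and a common multiple of them admits a tensor invariant, then the weights themselves admit one. Any number of factors is allowed. We split each symplectic weight into two type $A$ halves, exchanged by the reverse-complement involution, and show that the halves can be chosen integral and subject to the Horn inequalities. The only obstruction to rounding them has rank two, and the involution is used to remove it.
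\end{abstract}
\maketitle

\section{Introduction}

The triples of dominant weights $(\lambda,\mu,\nu)$ of a complex semisimple group for which $V(\lambda)\otimes V(\mu)\otimes V(\nu)$ has a nonzero invariant form a semigroup. Such a triple adds up to an element of the root lattice. The saturation problem asks whether the semigroup contains every triple that satisfies this lattice condition and has a positive multiple in the semigroup. Knutson and Tao \cite{KT99} showed that it does in type $A$, and Kapovich and Millson \cite{KM08} gave a saturation factor in every type. Saturation for $Spin_8$ is due to Kapovich, Kumar and Millson \cite{KKM09}, and a recent preprint \cite{OAI26} proves it for all even spin groups.

For the symplectic group $Sp_{2n}$ saturation fails, already when $n=2$. Belkale and Kumar \cite{BK10} proved that doubling the weights always suffices, and Sam \cite{Sam12} gave another proof. Min \cite{Min24} proved saturation for Newell--Littlewood numbers. This covers the stable range, where the lengths of two of the partitions add up to at most $n$. Kapovich and Millson \cite{KM06} computed the semigroups of $Sp_4$ and $G_2$, and conjectured that, for every group, saturation holds whenever the three weights are regular. The conjecture follows from the results above in types $A$ and $D$. We know of no earlier proof for symplectic groups of arbitrary rank. Their regular weights never lie in the stable range.

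Our main result, Theorem \ref{main}, proves the conjecture for $Sp_{2n}$, for all $n$. It allows any number of factors, and it only asks that the $n$ parts of each partition be distinct, so the last one may be zero.

The method resembles Santos' construction of symplectic keys \cite{San21}. There, each column of a Kashiwara--Nakashima tableau is split, following De Concini and Sheats \cite{DeC79,She99}, into a left and a right half. A type $A$ procedure then produces a left and a right key, and the reverse-complement map $\star$, which realizes the Lusztig involution, interchanges them. We work with highest weights instead of tableaux. A symplectic weight is split into two type $A$ weights $\Lambda$ and $\Lambda^\star$. By a restriction theorem of Belkale and Kumar, it is enough to find integral halves that satisfy the Horn inequalities. The real halves that do so form a polytope, and we try to round one of its vertices. If this always fails, every vertex carries an invariant, its core, which does not change along the edges and is compatible with $\star$. The core is then fixed by $\star$, and this determines it well enough to write down an integral solution.

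Some ingredients of the rounding have well known counterparts. Half-integral vertices supported on odd cycles are classical in matching theory \cite{Bal65,VV92}, and the removal of half-integral loops in pairs is also the strategy of \cite{Min24}, where it is carried out on honeycombs. Our two dimension counts are of the kind used by Kac and Schofield for general representations of quivers \cite{Kac80,Sch92}.

Section \ref{SecSplit} introduces splittings and collects the results that we quote. In Section \ref{SecPoly} we describe the vertices of the polytope of splittings in terms of odd cycles. In Section \ref{SecRound} we show that two odd cycles can be rounded together, with a single exception. Section \ref{SecStar} treats this exception by means of $\star$ and proves Theorem \ref{main}.

\section{Symplectic weights, splittings and Horn tuples}\label{SecSplit}

Fix $n\geq1$ and $s\geq 3$. We index the coordinates of $\R^{2n}$ by $1<\dots<n<\overline n<\dots<\overline 1$. The dominant weights of $Sp_{2n}$ are the partitions $\lambda=(\lambda_1\geq\dots\geq\lambda_n\geq0)$, and $V(\lambda)$ is the irreducible module of highest weight $\lambda$. The root lattice consists of the integer vectors with even sum. We call $\lambda$ \emph{strict} if $\lambda_1>\dots>\lambda_n\geq0$. The regular weights are the strict ones with $\lambda_n>0$.

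\subsection{Splittings of a weight}
For $v=(v_1,\dots,v_r)\in\R^r$ put $v^\star=(-v_r,\dots,-v_1)$. For a partition $\lambda$ put
\[
\widetilde\lambda=(\lambda_1,\dots,\lambda_n,-\lambda_n,\dots,-\lambda_1).
\]

\begin{definition}
A \emph{splitting} of $\lambda$ is a weakly decreasing vector $\Lambda\in\R^{2n}$ such that $\Lambda+\Lambda^\star=\widetilde\lambda$, that is, $\Lambda_i-\Lambda_{\overline i}=\lambda_i$ for $1\le i\le n$. It is \emph{integral} if $\Lambda\in\Z^{2n}$.
\end{definition}

The integral splittings are the dominant weights of $GL_{2n}$ that restrict to $\lambda$. They are related to split columns as follows. In Baker's embedding of type $C_n$ crystals into type $A_{2n-1}$ crystals \cite{Bak00}, the two halves of a column of height $k$ become columns of heights $k$ and $2n-k$. Up to a power of the determinant, an integral splitting keeps one half of each column of $\lambda$, and $\Lambda^\star$ keeps the other.

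\begin{example}
The partition $(3,1)$ has the splitting $(\frac32,\frac12,-\frac12,-\frac32)$, which is fixed by $\star$. It also has the integral splittings $(2,0,-1,-1)$ and $(1,1,0,-2)$, which are exchanged by $\star$.
\end{example}

\subsection{Horn tuples}
A \emph{tuple of rank $r$} is a list $a=(a^1,\dots,a^s)$ of weakly decreasing vectors in $\R^r$, called its \emph{rows}. It is a \emph{Horn tuple} if its rows are the spectra of $s$ Hermitian matrices with sum zero. The \emph{union} $a\sqcup b$ of two tuples is obtained by merging corresponding rows, and $a^\star$ by applying $\star$ to each row. Both operations preserve Horn tuples: take block diagonal matrices, or change all signs.

\begin{theorem}\label{quoted}
Let $\lambda^1,\dots,\lambda^s$ be dominant weights of $Sp_{2n}$.
\begin{enumerate}
\item \cite{Sja98,Kum14} If $V(N\lambda^1)\otimes\dots\otimes V(N\lambda^s)$ has a nonzero invariant for some $N\geq1$, then $(\widetilde\lambda^1,\dots,\widetilde\lambda^s)$ is a Horn tuple.
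\item \cite{Kly98,KT99} If a Horn tuple of rank $r$ has integer entries, then the tensor product of the irreducible $GL_r$-modules whose highest weights are its rows has a nonzero invariant. (See \cite{Ful00} for an arbitrary number of factors.)
\item \cite{BK10} Let $\Lambda^j$ be an integral splitting of $\lambda^j$ for each $j$. If the tensor product of the irreducible $SL_{2n}$-modules with highest weights $\Lambda^j$ has a nonzero invariant, then $V(\lambda^1)\otimes\dots\otimes V(\lambda^s)$ has a nonzero $Sp_{2n}$-invariant.
\end{enumerate}
\end{theorem}

Part (1) is the moment map criterion. It gives elements of the compact symplectic Lie algebra that lie in the prescribed orbits and have sum zero, and we view them as $2n\times 2n$ matrices.

\subsection{Flags and the factors of a Horn tuple}
Let $F=(F^1,\dots,F^s)$ be complete flags in $\C^r$. The \emph{position} of a subspace $U$ is
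\[
I(U)=\{(j,i)\mid U\cap F^j_i\not\subseteq F^j_{i-1}\}.
\]
It has $\dim U$ elements for each $j$, and $U'\subseteq U$ implies $I(U')\subseteq I(U)$.

Let $a$ be a tuple of rank $r$, and write $a(I)=\sum_{(j,i)\in I}a^j_i$. The \emph{spectrum} of $U/U'$ is the tuple formed by the entries of $a$ indexed by $I(U)\setminus I(U')$, and its \emph{degree} is the sum of these entries. Define filtrations by $F^j(t)=F^j_i$, where $i$ is the number of entries of $a^j$ that are at least $t$. The spectrum of $U/U'$ records the dimensions of the induced filtrations, so it depends only on the spaces $F^j(t)$.

The pair $(F,a)$ is \emph{semistable} if $\C^r$ has degree zero and no subspace has positive degree. It is \emph{stable} if, in addition, only $0$ and $\C^r$ have degree zero. If a linear map $f$ between semistable pairs preserves the filtrations, then
\[
0\leq\deg(\C^r/\ker f)\leq\deg(\operatorname{im}f)\leq0,
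\]
so $f$ identifies the filtrations on $\C^r/\ker f$ and on $\operatorname{im}f$. This gives the standard fact that semistable pairs, seen as filtered spaces, form an abelian category (compare \cite{FW94}). Its subobjects are the subspaces of degree zero and its simple objects are the stable pairs.

The $F$ that admit a chain of subspaces with prescribed positions form a constructible set. Hence the collection of all positions of chains is constant on a dense open set of $F$'s, whose elements we call \emph{general}. Let $\mathcal I_r$ be the set of positions of subspaces for general $F$. Schubert conditions are closed and Grassmannians are complete, so we have:
\begin{equation}\label{special}
\parbox{0.85\textwidth}{for every $F$ and every $I\in\mathcal I_r$, some subspace has a spectrum that is entrywise at least the tuple indexed by $I$.}
\end{equation}

\begin{theorem}\label{Kly}\cite{Kly98,Ful00}
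A tuple $a$ of rank $r$ is a Horn tuple if and only if its entries add up to zero and $a(I)\leq0$ for all $I\in\mathcal I_r$, that is, if and only if $(F,a)$ is semistable for general $F$.
\end{theorem}

We call a tuple $a$ \emph{stable} if $(F,a)$ is stable for some $F$. Let $m_a(j,t)$ be the number of entries of $a^j$ equal to $t$.

\begin{lemma}\label{stable}
Let $a$ be a stable tuple of rank $r$. Then $a(I)<0$ for every $I\in\mathcal I_r$ other than the positions of $0$ and $\C^r$. In particular, $a$ is a Horn tuple. Moreover,
\[
\sum_{j,t}m_a(j,t)^2\leq(s-2)r^2+2 .
\]
\end{lemma}
\begin{proof}
The first claim follows from \eqref{special}. The filtrations of a stable pair $(F,a)$ are a point in a product of partial flag varieties, of dimension
\begin{equation}\label{dim}
d(a)=\half\Big(sr^2-\sum_{j,t}m_a(j,t)^2\Big).
\end{equation}
By Schur's lemma, only the scalars of $GL_r$ fix this point. So $r^2-1\leq d(a)$.
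\end{proof}

\begin{example}\label{ranktwo}
Let $s=3$ and $r=2$, and let the entries of $a$ add up to zero. Then $a$ is a Horn tuple if and only if the three differences $a^j_1-a^j_2$ satisfy the triangle inequalities. It is stable if and only if they satisfy them strictly.
\end{example}

\begin{definition}
Let $a$ be a Horn tuple and $F$ general. Take a maximal chain $0=U_0\subset\dots\subset U_m=\C^r$ of subspaces of degree zero. The \emph{factors} of $a$ are the spectra of the quotients $U_k/U_{k-1}$.
\end{definition}

The factors are stable tuples, and their union is $a$.

\begin{proposition}\label{factors}
The multiset of factors of $a$ depends neither on $F$ nor on the chain. The factors of $a^\star$ are obtained by applying $\star$ to those of $a$.
\end{proposition}
\begin{proof}
For fixed $F$ this is the Jordan--H\"older theorem. The chains of degree zero have the same positions for all general $F$, and hence so do the longest ones.

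For the last claim, choose a general $F$ whose annihilator flags in the dual space are also general. The annihilator of $U$ has position $\{(j,r+1-i)\mid (j,i)\notin I(U)\}$, so its degree for $a^\star$ is the degree of $U$ for $a$. Annihilators therefore take a maximal chain for $a$ to a maximal chain for $a^\star$, and they apply $\star$ to each spectrum.
\end{proof}

\section{The polytope of splittings and its odd cycles}\label{SecPoly}

Until Theorem \ref{main}, we fix strict partitions $\lambda^1,\dots,\lambda^s$ such that $|\lambda^1|+\dots+|\lambda^s|$ is even and $(\widetilde\lambda^1,\dots,\widetilde\lambda^s)$ is a Horn tuple.

\subsection{The polytope}
Let $O$ be the set of pairs $(j,i)$ with $\lambda^j_i$ odd. It has even cardinality. Given $x$ in the cube $[-\half,\half]^O$, put $x_{(j,i)}=0$ for $(j,i)\notin O$, and define $\Lambda(x)=(\Lambda^1,\dots,\Lambda^s)$ by
\[
\Lambda^j_i=\half\lambda^j_i+x_{(j,i)},\qquad
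\Lambda^j_{\overline i}=-\half\lambda^j_i+x_{(j,i)} .
\]
We call these numbers the \emph{two entries of $(j,i)$}. Note that $\Lambda(-x)=\Lambda(x)^\star$.

An element $e\in O$ is \emph{free} at $x$ if $|x_e|<\half$. The entries of the free elements are exactly the non-integer entries of $\Lambda(x)$. So $\Lambda(x)$ is integral if and only if $x$ is a corner of the cube.

\begin{lemma}\label{cube}
For every $x$ in the cube, $\Lambda^j$ is a splitting of $\lambda^j$. A non-integer occurs at most once in $\Lambda^j$, and an integer occurs at most three times.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda^j$. The entry $\Lambda^j_i$ lies in the interval $[\lfloor\lambda_i/2\rfloor,\lceil\lambda_i/2\rceil]$, and $\Lambda^j_{\overline i}$ lies in its negative. Since $\lambda$ is strict, these $2n$ intervals are in decreasing order and meet only at integers. This proves the first two claims. An entry $\pm p$, with $p$ a positive integer, can only come from a part $2p-1$, $2p$ or $2p+1$. An entry $0$ can only come from a part $1$, at most once, or from a part $0$, twice.
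\end{proof}

Let $Q$ be the set of $x$ in the cube for which $\Lambda(x)$ is a Horn tuple. By Theorem \ref{Kly}, it is a polytope. It contains $0$, and $Q=-Q$.

\subsection{The graph of a point}

\begin{definition}
For $x\in Q$, the graph $\Gamma(x)$ has as \emph{nodes} the factors of $\Lambda(x)$ that have a non-integer entry. Its edges are the free elements, and each one joins the factors that contain its two entries. Loops and multiple edges are allowed.
\end{definition}

The graph is well defined by Proposition \ref{factors} and Lemma \ref{cube}. A loop counts twice towards the valency of its node, and is a cycle of length one. The entries of a factor add up to zero, so every node has valency at least two.

Let $L(x)$ be the space of $y\in\R^O$ that are supported on the free elements and add up to zero around every node, with loops counted twice. This is the kernel of the unsigned incidence matrix of $\Gamma(x)$. Recall that, for a connected graph with $v$ nodes, this matrix has rank $v-1$ if the graph is bipartite and rank $v$ otherwise.

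\begin{proposition}\label{face}
The space of directions of the smallest face of $Q$ containing $x$ is $L(x)$. If $x$ is a vertex of $Q$, then $\Gamma(x)$ is a disjoint union of an even number of odd cycles, and $x_e=0$ for every free $e$.
\end{proposition}
\begin{proof}
Fix a maximal chain $(U_k)$ of degree zero for $\Lambda(x)$. The inequalities indexed by the $I(U_k)$, and the bounds on the coordinates that are not free, are equalities at $x$. They remain equalities on the face, so its directions lie in $L(x)$.

Conversely, let $y\in L(x)$. For small $\epsilon$ of either sign, $x+\epsilon y$ lies in the cube. Each factor is moved to a tuple with sum zero, for which the strict inequalities of Lemma \ref{stable} still hold. So $\Lambda(x+\epsilon y)$ is a union of Horn tuples, and $x+\epsilon y\in Q$.

Each component of $\Gamma(x)$ has at least as many edges as nodes. Hence it contributes nothing to $L(x)$ if and only if it is an odd cycle. At a vertex of $Q$, all components are of this kind. If $e$ and $f$ are the edges at a node, with $e=f$ for a loop, then $x_e+x_f$ is an integer of absolute value less than $1$. So $x_f=-x_e$, and going around the odd cycle gives $x_e=0$.

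Finally, the coordinates of $x$ add up to zero, so an even number of them equal $\pm\half$. Since $|O|$ is even, the number of free elements is even, and so is the number of odd cycles.
\end{proof}

\section{Rounding odd cycles}\label{SecRound}

\subsection{One and two blocks}
A \emph{block} is a stable tuple with exactly two non-integer entries, both in $\half+\Z$. We call them its \emph{half entries}. To \emph{raise} or \emph{lower} a half entry is to add $\half$ or $-\half$ to it. The \emph{core} of a block is the list of its integer entries, row by row. If $x$ is a vertex of $Q$, the nodes of $\Gamma(x)$ are blocks. In this section no half entry is repeated within a row, so raising and lowering keep the rows weakly decreasing.

\begin{lemma}\label{one}
Raising one half entry of a block and lowering the other gives a Horn tuple.
\end{lemma}
\begin{proof}
The total sum is still zero. Each sum $a(I)$, with $I\in\mathcal I_r$, increases by at most $\half$ and becomes an integer, so it remains at most zero.
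\end{proof}

\begin{lemma}\label{two}
Let $b$ and $b'$ be blocks of ranks $r$ and $r'$, such that each half entry occurs only once in its row of $a=b\sqcup b'$. Let $a^+$ be obtained from $a$ by raising both half entries of $b$ and lowering both half entries of $b'$, and let $a^-$ be obtained by doing the opposite. If neither $a^+$ nor $a^-$ is a Horn tuple, then $b$ and $b'$ have the same rank and the same core, and
\[
\sum_{j}\sum_{t\in\Z}m_b(j,t)^2=(s-2)r^2 .
\]
\end{lemma}
\begin{proof}
We first show that every $I\in\mathcal I_{r+r'}$ with $a(I)=0$ indexes one of the tuples $\emptyset$, $b$, $b'$, $a$. Let $M$ and $M'$ be stable pairs with spectra $b$ and $b'$. They are not isomorphic, because their half entries differ. So the only subspaces of degree zero of the semistable pair $M\oplus M'$ are $0$, $M$, $M'$ and $M\oplus M'$. By \eqref{special}, some subspace of $M\oplus M'$ has a spectrum entrywise at least the tuple indexed by $I$. Its degree cannot be positive, so the two tuples are equal and the degree is zero. The claim follows.

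The tuple $a^+$ has integer entries with sum zero. As it is not a Horn tuple, $a^+(I)\geq1$ for some $I\in\mathcal I_{r+r'}$. But $a(I)\leq0$ and $a^+(I)-a(I)\leq1$. Hence $a(I)=0$, and $I$ contains both half entries of $b$ and neither half entry of $b'$. So $I$ indexes $b$.

Therefore every general $F$ has a subspace $U$ with spectrum $b$. The same argument for $a^-$ gives a subspace $U'$ with spectrum $b'$. The subobject $U\cap U'$ has no half entries, so it is zero by the first paragraph. Thus $\C^{r+r'}=U\oplus U'$. Since $a=b\sqcup b'$, comparing dimensions gives
\[
F^j(t)=(F^j(t)\cap U)\oplus(F^j(t)\cap U')\qquad\text{for all $j$ and $t$.}
\]
The pairs $(U,U')$ of complementary subspaces form a variety of dimension $2rr'$. General filtrations split along one of them, so $d(a)\leq 2rr'+d(b)+d(b')$. By \eqref{dim}, this says that
\[
(s-2)rr'\leq\sum_{j,t}m_b(j,t)\,m_{b'}(j,t).
\]

Only integers $t$ contribute to this sum. Let $m$ and $m'$ be the restrictions of $m_b$ and $m_{b'}$ to integer $t$, seen as Euclidean vectors. The half entries contribute $2$ to the sum in Lemma \ref{stable}, so $\|m\|^2\leq(s-2)r^2$ and $\|m'\|^2\leq(s-2)r'^2$. Hence
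\[
(s-2)rr'\leq\langle m,m'\rangle\leq\|m\|\,\|m'\|\leq(s-2)rr' .
\]
Equality holds throughout, so $\|m\|^2=(s-2)r^2$ and $m'=(r'/r)\,m$. Adding the coordinates gives $sr'-2=(r'/r)(sr-2)$. Therefore $r=r'$ and $m=m'$.
\end{proof}

\begin{example}
The blocks
\[
\big((\tfrac32,-\tfrac32),(2,-2),(2,-2)\big)\quad\text{and}\quad\big((\half,-\half),(1,-1),(1,-1)\big)
\]
have different cores. Here $a^-=(a^+)^\star$, so Lemma \ref{two} shows that
\[
a^+=\big((2,0,-1,-1),(2,1,-1,-2),(2,1,-1,-2)\big)
\]
is a Horn tuple. By Theorem \ref{quoted}, $V(3,1)\otimes V(4,2)\otimes V(4,2)$ has an $Sp_4$-invariant.
\end{example}

\subsection{Two cycles}
Let $x$ be a vertex of $Q$. Two cycles of $\Gamma(x)$ can be \emph{rounded together} if we can reset $x_e$ to $\pm\half$, on each of their edges, so that the union of their nodes becomes a Horn tuple. They are \emph{twins} if both are loops, and their nodes have rank two and the same core.

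\begin{proposition}\label{twins}
If two distinct cycles $C$ and $C'$ of $\Gamma(x)$ cannot be rounded together, then $s=3$ and they are twins.
\end{proposition}
\begin{proof}
Choose nodes $b$ of $C$ and $b'$ of $C'$. Suppose that one of the tuples of Lemma \ref{two}, say $a^+$, is a Horn tuple. Give the edges of $C$, starting and ending at $b$, the values $\half,-\half,\dots,\half$. This is possible because the length is odd. Do the same on $C'$, from $b'$ and with opposite signs. Then $b\sqcup b'$ becomes $a^+$, and every other node becomes a Horn tuple by Lemma \ref{one}. So the cycles can be rounded together, contrary to the hypothesis.

Hence the conclusion of Lemma \ref{two} holds for all choices of $b$ and $b'$. All the nodes of $C$ and $C'$ then have the same rank $r$ and the same core, which has $sr-2\geq1$ entries. By Lemma \ref{cube} there are at most three such nodes. The two lengths are odd, so both cycles are loops.

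Lemma \ref{cube} also shows that the common core has no repeated entry in a row, since such an entry would occur four times. The identity of Lemma \ref{two} now reads $sr-2=(s-2)r^2$, that is,
\[
(r-1)\big((s-2)r-2\big)=0 .
\]
The two entries of a loop lie in the same row, so $r\geq2$. Therefore $s=3$ and $r=2$.
\end{proof}

\begin{corollary}\label{majority}
Suppose that $Q$ contains no corner of the cube. Then $s=3$ and, for every vertex $x$ of $Q$, more than half of the cycles of $\Gamma(x)$ are twins of one another.
\end{corollary}
\begin{proof}
The graph $\Gamma(x)$ has $2h$ cycles, with $h\geq1$. Suppose they can be divided into pairs that can be rounded together. Rounding all the pairs gives a corner $x'$ such that $\Lambda(x')$ is a union of Horn tuples, so $x'\in Q$. Hence there is no such division, and $s=3$ by Proposition \ref{twins}.

List the cycles so that the members of each class of twins are consecutive. If no class had more than $h$ members, pairing the $i$-th cycle with the $(i+h)$-th would give such a division.
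\end{proof}

\section{The involution $\star$ and saturation in type $C$}\label{SecStar}

\subsection{The core of a vertex}
In this subsection we assume that $Q$ contains no corner of the cube. For a vertex $x$ of $Q$, let $\kappa(x)$ be the common core of the twins in Corollary \ref{majority}. We call it the \emph{core of $x$}. Proposition \ref{factors} gives
\begin{equation}\label{star}
\kappa(-x)=\kappa(x)^\star .
\end{equation}
This is our counterpart of the relation between left and right keys in \cite{San21}.

\begin{proposition}\label{constant}
All the vertices of $Q$ have the same core. In particular, this core is fixed by $\star$.
\end{proposition}
\begin{proof}
The graph of a polytope is connected, so it is enough to consider adjacent vertices $x$ and $x'$. Let $z$ be their midpoint. By Proposition \ref{face}, $L(z)$ is spanned by $y=x'-x$. So one component $D$ of $\Gamma(z)$ carries $y$, and the other components are odd cycles, say $c$ of them. The incidence matrix of $D$ has a one-dimensional kernel, so $D$ has at most one more edge than it has nodes. Its cycle space over $\Z/2\Z$ therefore has dimension at most two.

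Take a maximal chain of degree zero for $\Lambda(z)$. The degree of each member is an affine function on the segment $[x,x']$, nowhere positive and zero at $z$. So it vanishes on the whole segment, and the chain can be refined to maximal chains for $\Lambda(x)$ and for $\Lambda(x')$.

The entries of the nodes outside $D$ are constant on the segment. Their quotients remain stable and are not refined. So the $c$ odd cycles belong to both $\Gamma(x)$ and $\Gamma(x')$. The remaining cycles of $\Gamma(x)$, say $k$ of them, are made of edges of $D$. Undoing the refinement turns them into edge-disjoint closed trails of $D$, which are independent in the cycle space. Hence $k\leq2$. In the same way $\Gamma(x')$ has $k'\leq2$ remaining cycles.

Suppose that $\kappa(x)\neq\kappa(x')$. Let the twins with core $\kappa(x)$ in $\Gamma(x)$ consist of $u$ common cycles and $t$ remaining ones, and define $u'$ and $t'$ for $x'$ in the same way. Then $u+u'\leq c$. Since $c+k$ and $c+k'$ are even, Corollary \ref{majority} gives
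\[
u+t\geq\frac{c+k}2+1,\qquad u'+t'\geq\frac{c+k'}2+1 .
\]
Adding these inequalities, we obtain
\[
t+t'\geq\half(k+k')+2\geq\half(t+t')+2 .
\]
Therefore $t=t'=2$, and the remaining cycles are two loops at $x$ and two loops at $x'$.

These are also loops of $D$, which has at most two. So they are the same two edges $e$ and $f$ at both vertices, and deleting them from $D$ leaves a tree. By Proposition \ref{face}, both $x$ and $x'$ vanish on $e$ and $f$. Hence $y$ is supported on the tree, whose incidence matrix has zero kernel. So $y=0$, a contradiction.

The last claim follows from \eqref{star} and $Q=-Q$.
\end{proof}

\subsection{Saturation for strict partitions}

\begin{theorem}\label{main}
Let $s\geq3$, and let $\lambda^1,\dots,\lambda^s$ be strict dominant weights of $Sp_{2n}$ with $|\lambda^1|+\dots+|\lambda^s|$ even. The following are equivalent.
\begin{enumerate}
\item $V(\lambda^1)\otimes\dots\otimes V(\lambda^s)$ has a nonzero invariant.
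\item $V(N\lambda^1)\otimes\dots\otimes V(N\lambda^s)$ has a nonzero invariant for some $N\geq1$.
\item $(\widetilde\lambda^1,\dots,\widetilde\lambda^s)$ is a Horn tuple.
\item There are integral splittings of $\lambda^1,\dots,\lambda^s$ that form a Horn tuple.
\end{enumerate}
In particular, the conjecture of Kapovich and Millson on regular weights holds for $Sp_{2n}$.
\end{theorem}
\begin{proof}
The implication $(1)\Rightarrow(2)$ is trivial, while $(2)\Rightarrow(3)$ and $(4)\Rightarrow(1)$ follow from Theorem \ref{quoted}. Assume (3). If $Q$ contains a corner of the cube, then (4) holds. So suppose that it does not. Then $s=3$.

Take a vertex $x$ of $Q$ and two twins of $\Gamma(x)$ with core $\kappa(x)$. After renumbering the weights, their half entries lie in the first row. By Proposition \ref{constant}, their nodes are
\begin{align*}
b&=\big((\tfrac\alpha2,-\tfrac\alpha2),\,(p,-p),\,(q,-q)\big),\\
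b'&=\big((\tfrac\beta2,-\tfrac\beta2),\,(p,-p),\,(q,-q)\big),
\end{align*}
where $\alpha$ and $\beta$ are odd parts of $\lambda^1$, and $p$ and $q$ are integers. By Example \ref{ranktwo}, the triples $(\alpha,2p,2q)$ and $(\beta,2p,2q)$ satisfy the triangle inequalities strictly. In particular $p\geq1$.

The second row of $\Lambda(x)$ thus contains each of $p$ and $-p$ at least twice. A part $2p$ of $\lambda^2$ gives one entry $p$ and one entry $-p$. A part $2p+1$ or $2p-1$ gives at most one entry in $\{p,-p\}$, and the other parts give none. Hence
\[
(\lambda^2_{i-1},\lambda^2_i,\lambda^2_{i+1})=(2p+1,\,2p,\,2p-1)
\]
for some $i$, and each of $p$ and $-p$ occurs exactly twice. So there is no third twin with this core. By Corollary \ref{majority} and Proposition \ref{face}, $\Gamma(x)$ has no other cycle, and all the factors other than $b$ and $b'$ have integer entries.

One of the parts $2p\pm1$ gives an entry $p$ and the other gives an entry $-p$. This forces $x_{(2,i-1)}=x_{(2,i+1)}=\pm\half$. Replacing $x$ by $-x$ if necessary, we may assume that the common value is $-\half$.

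Now raise the four half entries in the first row, and subtract $1$ from both entries of $(2,i)$. The second row changes as follows:
\[
\begin{array}{c|cccccc}
\text{index}& i-1&i&i+1&\overline{i+1}&\overline i&\overline{i-1}\\ \hline
\text{before}&p&p&p-1&-p&-p&-p-1\\
\text{after}&p&p-1&p-1&-p&-p-1&-p-1
\end{array}
\]
It is still weakly decreasing, so the three new rows are integral splittings. The new tuple is the union of the factors of $\Lambda(x)$ other than $b$ and $b'$, together with
\begin{gather*}
\big((\tfrac{1+\alpha}2,\tfrac{1-\alpha}2),\,(p-1,-p),\,(q,-q)\big),\\
\big((\tfrac{1+\beta}2,\tfrac{1-\beta}2),\,(p,-p-1),\,(q,-q)\big).
\end{gather*}
Both of these have sum zero. Their differences are $(\alpha,2p-1,2q)$ and $(\beta,2p+1,2q)$. These satisfy the triangle inequalities, because the integer triples $(\alpha,2p,2q)$ and $(\beta,2p,2q)$ satisfy them strictly. So the new tuple is a union of Horn tuples, and (4) holds.
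\end{proof}

\begin{example}\label{hole}
One regular weight is not enough. Take $n=2$ and the weights $(3,1)$, $(2,2)$, $(2,2)$. The tuple $\Lambda(0)$ is the union of the two blocks
\[
\big((\tfrac32,-\tfrac32),(1,-1),(1,-1)\big)\quad\text{and}\quad\big((\half,-\half),(1,-1),(1,-1)\big),
\]
so it is a Horn tuple. The blocks have the same core, which is fixed by $\star$. Here, however, the repeated entries come from equal parts, and the last step of the proof is not available. Indeed,
\[
V(2,2)^{\otimes2}=V(4,4)\oplus V(4,2)\oplus V(4,0)\oplus V(2,2)\oplus V(2,0)\oplus V(0,0)
\]
does not contain $V(3,1)$.
\end{example}

\section{Final Remarks}

For three factors, condition (3) of Theorem \ref{main} says that a real hive with a given boundary exists \cite{KT99}. So, for strict partitions, the nonvanishing of a symplectic tensor product multiplicity is decided by a parity check and a linear program. It can therefore be decided in polynomial time, with $n$ part of the input.

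For $Sp_4$, saturation can only fail when at least two of the three partitions have equal parts \cite{KM06}. We do not know whether two strict partitions are enough in every rank. Lemma \ref{cube} fails when an odd part is repeated, so this would need a further idea.

We have proved the conjecture of Kapovich and Millson in type $C$ only. The theorem of Belkale and Kumar has a version for $SO_{2n+1}$, and splittings with a middle entry may be useful there. The spin weights, however, are not restrictions of weights of $SL_{2n+1}$.

\end{document}
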